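\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\bv}{\mathsf{v}}
\newcommand{\bw}{\mathsf{w}}
\newcommand{\eu}{\mathsf{e}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\BOS}{\mathbf{B}^{\mathrm{OS}}}
\newcommand{\QM}{\mathsf{QM}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Const}{\mathrm{Const}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ind}{ind}
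\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}

\begin{document}

\title{Quantum difference equation for self-dual GIT quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the quantum difference equation of a smooth GIT quotient
$X=\mu^{-1}(0)/\!\!/G$ whose quotient stack has a self-dual tangent class.
This covers all smooth symplectic reductions $T^*M/\!\!/\!\!/\!\!/G$ by a
connected reductive group and all symmetric quiver varieties. The
difference operators are products of wall operators, and each wall operator
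is given by a closed formula, rational in the K\"ahler variables. No scalar
is left undetermined. For Nakajima varieties with the standard stability
condition, we show that the unknown constant in the theorem of Okounkov and
Smirnov equals $1$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The quantum difference equation}

\subsubsection{}

K-theoretic counts of quasimaps from $\mathbb{P}^1$ to a GIT quotient $X$
are controlled by the capping operator $\bJ(z)$, see \cite{O}. This is a
series in the K\"ahler variables $z$ which acts in the equivariant K-theory
of $X$ and depends on the weight $q$ of the rotation of $\mathbb{P}^1$. For
a tautological line bundle $\cL$, it satisfies the quantum difference
equation
\begin{equation}\label{qde}
\bJ(zq^{\cL})\,\cL=\bM_\cL(z)\,\bJ(z)\,.
\end{equation}
When $X$ is a Nakajima variety, Okounkov and Smirnov \cite[Theorem 9]{OS}
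proved that
\begin{equation}\label{OSformula}
\bM_\cL(z)=\Const\cdot\cL\;\BOS_{x_m}(z)\cdots\BOS_{x_1}(z)\,.
\end{equation}
Here $x_1,\dots,x_m$ are the points where a path from a distinguished alcove
$\nabla$ to $\nabla-\cL$ meets the walls of a periodic hyperplane
arrangement, and $\BOS_x$ is built from a subalgebra of the quantum loop
algebra of the quiver.

\subsubsection{}

The proof of \eqref{OSformula} rests on the commutation of \eqref{qde} with
the quantum Knizhnik--Zamolodchikov equations. It therefore needs the tensor
product structure of quiver varieties. It also leaves open the scalar
$\Const$, which may depend on $z$. The wall operators are defined through
the solution of the ABRR equation, and are made explicit in \cite{OS} for
walls of $\mathfrak{sl}_2$ and Heisenberg type.

\subsubsection{}

Later, Zhu proved that $\bM_\cL$ is rational for Nakajima varieties
\cite{Zhu1}, realized the wall subalgebras in shuffle algebras \cite{Zhu2},
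and constructed algebraic difference equations for general shuffle algebras
\cite{Zhu3}. He compares these with quasimap counts for Nakajima varieties,
again up to a constant \cite[Theorem 6.4]{Zhu3}. The behavior of the
equations under a change of stability is studied in \cite{Zhou,WC}. For
symmetric quiver varieties, which need not be symplectic, Cao, Okounkov,
Zhou and Zhou \cite{COZZ1,COZZ2} found the quantum connection in cohomology,
allowing potentials under an injectivity hypothesis. We know of no analog of
\eqref{OSformula} for these varieties, or for a general nonabelian gauge
group.

\subsection{A closed formula for wall operators}

\subsubsection{}

Let $G$ be a connected reductive group, $\mu:Y\to E$ an equivariant map
between two representations, and $X$ the quotient of the semistable locus of
$\mu^{-1}(0)$. We assume that the action on this locus is free, that $\mu$ is
a submersion there, and that the virtual $G$-module $Y-E-\fg$ is self-dual.
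The virtual structure sheaf is symmetrized as in Section \ref{s_Pi}.

Theorem \ref{main} states that
$$
\bM_\cL(z)=\cL\;\bB_{x_m}(z)^{\pm1}\cdots\bB_{x_1}(z)^{\pm1}\,,
\qquad
\bB_x(z)=\sum_\sigma g_\sigma(zq^{-x})\,\mathsf{H}_{x,\sigma}\,.
$$
The sum runs over finitely many cones $\sigma$ of cocharacters of $G$. The
operator $\mathsf{H}_{x,\sigma}$ does not involve $z$ or $q$. It extends a
class from $X$ to the quotient stack, takes a leading term, and applies Hall
induction. The scalar $g_\sigma$ is a geometric series over the lattice
points of $\sigma$. For a symplectic reduction of $T^*M$ it is
\begin{equation}\label{monopole}
g_\sigma(z)=\sum_{\lambda\in\sigma}\hbar^{\Delta(\lambda)}z^\lambda\,,
\qquad
\Delta(\lambda)=\frac12\sum_{\beta\in M}|\langle\beta,\lambda\rangle|
-\sum_{\alpha>0}|\langle\alpha,\lambda\rangle|\,,
\end{equation}
where $\Delta$ is the exponent in the monopole formula of \cite{CHZ}. All of
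this holds in nonlocalized equivariant K-theory, with arbitrary supports in
the affine quotient. No assumption is made on torus fixed points or on
Kirwan surjectivity.

\subsubsection{}

For Nakajima varieties with the standard stability condition, Theorem
\ref{const} states that
$$
\Const=1\,,\qquad \BOS_x=\bB_x\,.
$$
Thus our formula evaluates the operators of \cite{OS} for every quiver. The
value $\Const=1$ was expected in \cite[Sections 6.3.6 and 7.3.5]{OS} for
instanton moduli spaces and for $T^*\Gr(k,n)$ with $k\le n/2$. For $k>n/2$ a
nontrivial constant was expected there, and Theorem \ref{const} shows that
there is none.

\subsubsection{}

The proof of Theorem \ref{main} uses no quantum groups. We insert into the
vertex function a class on the stack whose weights lie in a window. The
window bounds the growth of the vertex at $q=0$ and $q=\infty$, while the
ratio of the vertices for two windows is a Laurent polynomial in $q$ in each
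degree. For adjacent windows, this forces the ratio to be a monomial in each
degree, so it can be read off at $q=0$.

Several of these ideas have earlier sources. Rigidity arguments for quasimap
counts are due to Okounkov \cite{O}. For Nakajima varieties, Aganagic and
Okounkov \cite{AO} expressed the capping operator as a vertex with
descendents, and Proposition \ref{capping} extends their theorem. The
elliptic counterpart for general $G$ is in \cite{O2}. Limits $q\to0$ with
shifted K\"ahler variables were used to study wall operators in
\cite{KS,Sm}. The windows, and the reduction step in Section \ref{s_win},
come from \v{S}penko--Van den Bergh \cite{SV} and Halpern-Leistner--Sam
\cite{HLS}. We prove the K-theoretic statement directly, because we do not
impose the genericity hypothesis of \cite{HLS}. For quivers, the leading
terms that we use are of the kind that define Negu\c{t}'s slope coproducts
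\cite{N}.

The closest work is the thesis of Dinkins \cite{D}. He extended \cite{AO} to
all slopes and so exhibited the $\BOS_x$ as ratios of vertex functions. His
equations retain the unknown constant, although the statement of his theorem,
together with the periodicity \eqref{period}, gives another route to Theorem
\ref{const}. Our proofs do not use \cite{D}.

\subsection{Other directions}

We do not treat orbifold quotients, or quotients which are not self-dual.
Theorem \ref{main} holds for every stability condition with a smooth
quotient, but the comparison with \cite{OS} is made only for the standard
one. The version with supports is intended for applications to critical
K-theory, see Remark \ref{r_crit}. We do not compare it with the quasimap
invariants of critical loci used in \cite{COZZ1}.

\section{Quasimaps to GIT quotients}

\subsection{Self-dual quotients}

\subsubsection{}

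Let $G$ be a connected complex reductive group with Lie algebra $\fg$,
maximal torus $H$, Weyl group $W$, and cocharacter lattice $\Lambda$. Let $T$
be a torus and let $\mu:Y\to E$ be an equivariant polynomial map of
finite-dimensional $G\times T$-modules. Set
$$
Z=\mu^{-1}(0)\,,\qquad \cT=Y-E-\fg\,.
$$
Fix $\theta$ in the character lattice $\Char(G)$. We assume:
\begin{itemize}
\item[(A1)] the $\theta$-semistable locus $Z^{ss}$ is nonempty, $G$ acts on
it freely, and $\mu$ is a submersion along it;
\item[(A2)] $\cT=\cT^\vee$ in the representation ring of $G$.
\end{itemize}
Then $X=Z^{ss}/G$ is smooth with tangent class $\cT$. Characters
$\cL\in\Char(G)$ descend to line bundles on $X$, and $\theta$ is ample. By
(A1), a small perturbation of $\theta$ does not change $Z^{ss}$. Condition
(A2) says equivalently that the $G$-module $Y\oplus E^\vee$ is self-dual.

\subsubsection{}

Sums and products over $\beta\in U$ run over the $H\times T$-weights of a
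virtual module $U$, with multiplicities. We put
$\eu(U)=\prod_{\beta\in U}(1-\beta^{-1})$. Given $\lambda\in\Lambda$, we write
$n_\beta=\langle\beta,\lambda\rangle$, and we denote by $U^\lambda$, $U_{>0}$,
$U_{\ge0}$, etc.\ the parts of $U$ on which $n_\beta=0$, $n_\beta>0$,
$n_\beta\ge0$, etc. The Hilbert--Mumford criterion gives
\begin{equation}\label{HM}
\lambda\ne0\,,\quad Z^{ss}\cap Y_{\ge0}\neq\varnothing
\quad\Longrightarrow\quad\langle\theta,\lambda\rangle>0\,.
\end{equation}

\subsubsection{}\label{s_Pi}

The symmetrized virtual structure sheaf is usually defined using a
polarization. We need less, namely a virtual $G\times T$-module $\Pi$ with
\begin{equation}\label{Pi}
2\sum_{\beta\in\Pi}n_\beta^2=\sum_{\beta\in\cT}n_\beta^2
\qquad\text{for all }\lambda\in\Lambda\,.
\end{equation}
We fix such a $\Pi$ as part of the data. The main examples are these.
\begin{itemize}
\item Symplectic reductions: $G$ is arbitrary,
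$Y=M\oplus\hbar^{-1}M^\vee$, $E=\hbar^{-1}\fg^\vee$, and $\mu$ is the moment
map. Any polarization, such as $M-\fg$, can serve as $\Pi$.
\item Any data satisfying (A1) and (A2) with $G=\prod GL(V_i)$, for instance
a framed symmetric quiver with $E=0$. Here $\Pi$ always exists. Indeed,
$\frac12\sum_{\beta\in\cT}\beta\otimes\beta$ is an integral $W$-invariant
symmetric bilinear form on $\Lambda$. Every such form is an integer
combination of the forms $\sum_{\beta\in U}\beta\otimes\beta$ for $U=V_i$,
$\det V_i$ and $\det V_i\otimes\det V_j$.
\end{itemize}

\subsubsection{}

Fix a closed $T$-invariant subset $S\subset\Spec\C[Z]^G$, for example the
whole space. Our K-groups are Grothendieck groups of $T$-equivariant coherent
sheaves supported over $S$, with rational coefficients. We omit $T$ and $S$
from the notation and write $K=K(X)$. All correspondences below lie over
$\Spec\C[Z]^G$, so they preserve the support condition.

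\subsection{Restriction and induction}

\subsubsection{}

Let $G_\lambda\subset P_\lambda$ be the Levi and parabolic subgroups with Lie
algebras $\fg^\lambda\subset\fg_{\ge0}$, and let $Z^\lambda=Z\cap Y^\lambda$.
We view classes on $Z$ as complexes on $Y$ supported on $Z$. Derived
restriction to $Y^\lambda$ gives
$$
\res_\lambda:K_G(Z)\to K_{G_\lambda}(Z^\lambda)\,,\qquad
\res_\lambda:K_H(Z)\to K_{H}(Z^\lambda)\,.
$$
The targets are graded by the weight of $\lambda$. Let $\deg_\lambda f$ be the
largest weight in $\res_\lambda f$, or $-\infty$ if this class is zero. Let
$q^{-\lambda}$ be the operator which multiplies the part of weight $k$ by
$q^{-k}$.

\subsubsection{}\label{s_ind}

Put $F_\lambda=(Z^{ss}\cap Y_{\ge0})/P_\lambda$. The natural map
$F_\lambda\to X$ is projective. Hall induction
$$
\ind_\lambda:K_{G_\lambda}(Z^\lambda)\to K
$$
is the following composition. Pull back $P_\lambda$-equivariantly to
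$Z^\lambda\times Y_{>0}$, where $\mu$ takes values in $E_{>0}$. Tensor with the
Koszul complex of this section of $E_{>0}$. Then restrict to the semistable
locus and push forward along $F_\lambda\to X$.

\subsubsection{}

The weights of $Y$, $E$ and $\fg$ define a hyperplane arrangement in
$\Lambda\otimes\R$, which we may enlarge by finitely many rational
hyperplanes. By a \emph{cone} we mean one of its relatively open faces,
including $\{0\}$. The closure of a cone contains no line, because $G$ acts
faithfully on $Y$. By a \emph{ray} we mean the primitive generator of a
one-dimensional cone. The maps $\res_\lambda$ and $\ind_\lambda$ depend only on
the cone $\sigma$ containing $\lambda$, and we also label them by $\sigma$.

\begin{Lemma}\label{rays}
Let $\phi:\Lambda\otimes\R\to\R$ be linear on the closure of every cone, and
suppose $\deg_\rho f\le\phi(\rho)$ for all rays $\rho$. Then
$\deg_\lambda f\le\phi(\lambda)$ for all $\lambda\in\Lambda$. The component of
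$\res_\lambda f$ of weight $\phi(\lambda)$ is the same for all $\lambda$ in a
cone $\sigma$, and it vanishes unless $\phi$ is integral on
$\overline\sigma\cap\Lambda$.
\end{Lemma}

\begin{proof}
Let $\lambda\in\sigma$. The torus generated by $\overline\sigma\cap\Lambda$ acts
trivially on $Y^\lambda$. Let $\chi$ be one of its weights in $\res_\lambda f$.
For a ray $\rho\in\overline\sigma$, the map $\res_\lambda$ factors through
$\res_\rho$, so $\langle\chi,\rho\rangle\le\phi(\rho)$. Since $\lambda$ is a
strictly positive combination of these rays, we get
$\langle\chi,\lambda\rangle\le\phi(\lambda)$, with equality exactly when
$\chi=\phi$ on $\overline\sigma$.
\end{proof}

\subsection{The vertex and the capping operator}

\subsubsection{}

We use the moduli spaces of \cite{CKM} and \cite[Section 6]{O}. A quasimap is
a map $C=\mathbb{P}^1\to[Z/G]$ which generically lands in $X$. It has a degree
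$d\in\Hom(\Char(G),\Z)$, and $(\theta,d)>0$ unless it is constant. The same
holds for all perturbations of $\theta$, so the degrees lie in a closed cone
on which $\theta$ is strictly positive. All series in $z$ are supported in
this cone. For $x\in\Char(G)\otimes\R$, the substitution $z\mapsto zq^x$ means
$z^d\mapsto q^{(x,d)}z^d$. A cocharacter $\lambda$ has a degree, and hence
defines a monomial $z^\lambda$.

Let $\C^\times_q$ act on $C$ with tangent weights $q$ at $p_1$ and $q^{-1}$ at
$p_2$. Let $\QM_{\mathrm{ns}}$ be the space of quasimaps which send $p_1$ to
$X$. It is open in the space $\QM_{\mathrm{rel}}$ of quasimaps relative to
$p_1$, whose domain may acquire a chain of rational curves at $p_1$. The
latter is a Deligne--Mumford stack, and
$\ev_1:\QM^d_{\mathrm{rel}}\to X$ is proper. A $G$-module $U$ induces a
bundle $\underline U$ on the domain. We twist all counts by the line bundle
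$$
\mathsf{t}=\det H^\bullet\big(\underline\Pi(-p_1)\big)^{-1}.
$$
Section \ref{s_norm} compares this with the usual normalization.

\subsubsection{}

Consider $\ev_2:\QM_{\mathrm{rel}}\to[Z/G]$, where $Z$ is the derived zero
locus and the source has the derived structure of a mapping stack. Over the
smooth stack of domains, its relative tangent complex is
$$
R\Gamma\big([\,\underline\fg\to\underline Y\to\underline E\,](-p_2)\big)\,,
$$
with the three terms in degrees $-1,0,1$. By (A1), the first arrow is an
injection of sheaves and the second has a torsion cokernel. So this complex
has amplitude $[0,1]$. Thus $\ev_2$ is quasi-smooth and has a virtual
pullback $\ev_2^!$, see \cite{Qu}. It is defined on all of $K_G(Z)$ and takes
values in nonlocalized K-theory. Compare the integrality of descendent
insertions in \cite{AO}.

\subsubsection{}

Let $K_\loc$ be obtained from $K[q^{\pm1}]$ by inverting all $1-tq^j$, where
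$j\ne0$ and $t$ is a character of $T$. It contains $K[q^{\pm1}]$, and its
elements have Laurent expansions at $q=0$ and $q=\infty$ with coefficients in
$K$. The \emph{vertex} with insertion $f\in K_G(Z)$ is
$$
\bV(f)=\sum_d z^d\,\ev_{1*}\big(\QM^d_{\mathrm{ns}},\,
\mathsf{t}\otimes\ev_2^!f\big)\in K_\loc[[z]]\,,
$$
where the pushforward is defined by $\C^\times_q$-localization. The same
formula on the open set $\ev_2^{-1}(X)\subset\QM_{\mathrm{rel}}$, with $f\in K$,
defines the \emph{capping operator} $\bJ=1+O(z)$. We extend maps
$K\to K_\loc[[z]]$ by linearity to operators on $K_\loc[[z]]$. The operator
$\bM_\cL$ is defined by \eqref{qde}.

\subsubsection{}

Since $f$ need not be a perfect complex on $Z$, we record the form that
virtual localization takes for it.

\begin{Lemma}\label{localization}
Let $F$ be a $\C^\times_q$-fixed component of $\QM^d_{\mathrm{rel}}$ on which
$\C^\times_q$ acts in the fiber over $p_2$ through $-\lambda$. Let
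$\pi:F\to[Z^\lambda/G_\lambda]$ be the map induced by $\ev_2$, with the fixed
part of the relative obstruction theory. The contribution of $F$ to
$\ev_2^!f$ is
$$
\frac{\pi^!\big(q^{-\lambda}\res_\lambda f\big)}
{\eu\big(N^{\mathrm{vir}}_F+q^{-\lambda}E_{\ne0}\big)}\,.
$$
\end{Lemma}

\begin{proof}
We follow \cite{GP}. The moduli space is a global quotient, so $\ev_2$ factors
equivariantly through a closed embedding $j:\QM^d_{\mathrm{rel}}\to A_Z$. Here
$A\to[Y/G]$ is a smooth map from a Deligne--Mumford stack, and $A_Z$ is the
preimage of $[Z/G]$. The embedding $j$ is quasi-smooth, with a normal bundle
$\mathcal E$, and $\ev_2^!f=j^!f_A$, where $f_A$ is the flat pullback of $f$.

Let $i$ be the inclusion of the fixed locus of $A$. Localization on the smooth
stack $A$, with supports in $A_Z$, gives
$f_A=i_*\big(i^*f_A/\eu(TA^{\mathrm{mov}})\big)$. Near $F$, the fixed locus of
$A$ is smooth over $[Y^\lambda/G_\lambda]$, so $i^*f_A$ is the flat pullback of
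$q^{-\lambda}\res_\lambda f$.

The map $j^!$ commutes with $i_*$. By the excess formula, on the fixed locus it
is $\eu(\mathcal E^{\mathrm{mov}})$ times the virtual pullback defined by
$\mathcal E^{\mathrm{fix}}$. The composition of this virtual pullback with the
flat one is $\pi^!$. It remains to take moving parts in the equality
$TA-\mathcal E=T^{\mathrm{vir}}+\ev_2^*E$.
\end{proof}

\subsubsection{}

For $\lambda\in\Lambda$ define
\begin{align*}
\cN^-_\lambda&=\sum_{\beta\in\cT_{>0}}\beta\,(q^{-1}+\dots+q^{-n_\beta})
+\sum_{\beta\in E_{>0}}\beta\,q^{-n_\beta}\,,\\
\cN^+_\lambda&=-\sum_{\beta\in\cT_{<0}}\beta\,(q+\dots+q^{|n_\beta|-1})
+\sum_{\beta\in E_{<0}}\beta\,q^{|n_\beta|}\,,\\
\mathsf{a}_\lambda&=\frac{1}{\eu(\cN^-_\lambda+\cN^+_\lambda)}
\prod_{\beta\in\Pi}\beta^{-n_\beta}q^{n_\beta(n_\beta+1)/2}\,.
\end{align*}

\begin{Proposition}\label{vertex}
For every $f\in K_G(Z)$,
\begin{equation}\label{Vsum}
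\bV(f)=\sum_{\lambda\textup{ dominant}}z^\lambda\,
\ind_\lambda\big(\mathsf{a}_\lambda\;q^{-\lambda}\res_\lambda f\big)
=f|_X+O(z)\,,
\end{equation}
and
\begin{equation}\label{poly}
\bJ\,\bV(f)\in K[q^{\pm1}][[z]]\,.
\end{equation}
For $d\ne0$, the coefficient of $z^d$ in $\bJ$ vanishes at $q=0$ and is
regular at $q=\infty$.
\end{Proposition}

\begin{proof}
At a fixed point of $\QM_{\mathrm{ns}}$, the $G$-bundle is equivariant, and the
action in the fiber over $p_1$ is trivial by (A1). So the bundle comes from a
unique dominant $\lambda$. A weight $\beta$ gives the line bundle
$\cO(n_\beta)$, with $q$-weights $1$ at $p_1$ and $q^{-n_\beta}$ at $p_2$. We
have
$$
H^\bullet(\cO(n))=
\begin{cases}
1+q^{-1}+\dots+q^{-n}\,,&n\ge0\,,\\
-(q+\dots+q^{|n|-1})\,,&n<0\,.
\end{cases}
$$
Hence the invariant sections of $\underline Y$ form $Y_{\ge0}$, the invariant
automorphisms form $P_\lambda$, and the fixed locus of type $\lambda$ is
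$F_\lambda$. For any module $U$, the fixed part of
$R\Gamma(\underline U(-p_2))$ is $U_{>0}$. Therefore
$\ev_{1*}\pi^!=\ind_\lambda$. The same formula for $H^\bullet(\cO(n))$ gives
$N^{\mathrm{vir}}+q^{-\lambda}E_{\ne0}=\cN^-_\lambda+\cN^+_\lambda$, and it
identifies $\mathsf{t}$ with the product over $\Pi$ in $\mathsf{a}_\lambda$. Now
Lemma \ref{localization} yields \eqref{Vsum}.

The remaining fixed loci of $\QM_{\mathrm{rel}}$ are $F_\lambda\times_X\mathsf R$,
where $\mathsf R$ is the space of quasimaps from the chain attached at $p_1$.
The obstruction theory and $\mathsf{t}$ split along the node, as in
\cite[Section 7]{O}. The only moving weight on the side of the chain is the
smoothing of the node. Thus the loci with $\lambda=0$ give
$$
\bJ\gamma=\gamma+\sum_{d\ne0}z^d\,\ev_{1*}\Big(\mathsf R^d,\,
\frac{\mathsf{t}\otimes\ev_{\mathrm{node}}^!\gamma}{1-q^{-1}\psi}\Big)\,,
$$
where $\psi$ is the cotangent line of the chain at the node. This proves the
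last claim. By Lemma \ref{localization} and base change, the sum over all
fixed loci is $\bJ\,\bV(f)$. This sum is the pushforward of
$\mathsf{t}\otimes\ev_2^!f$ along a proper map, which proves \eqref{poly}.
\end{proof}

\subsubsection{}

We introduce
\begin{gather*}
\delta=\tfrac12(\det\Pi-\det E)\in\Char(G)\otimes\R\,,\qquad
\eta(\lambda)=\tfrac14\sum_{\beta\in Y+E-\fg}|n_\beta|\,,\\
\kappa(\lambda)=\prod_{\beta\in\cT_{<0}}(-\beta)^{n_\beta}
\prod_{\beta\in\Pi}\beta^{-n_\beta}\,,\qquad
D_\lambda=\prod_{\beta\in(Y-\fg)_{<0}}(-\beta)\,,\qquad
D'_\lambda=\prod_{\beta\in E_{>0}}(-\beta)\,.
\end{gather*}
By (A2) and the bilinear form of \eqref{Pi}, the $H$-weight of
$\kappa(\lambda)$ is $\frac12\sum_{\cT}n_\beta\beta-\sum_\Pi n_\beta\beta=0$.
So $\kappa(\lambda)$ is a character of $T$ up to sign. It is multiplicative in
$\lambda$ on the closure of each cone. The classes $D_\lambda$ and $D'_\lambda$
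depend only on the cone of $\lambda$.

\begin{Lemma}\label{asymp}
The leading terms of $\mathsf{a}_\lambda$ are
$$
\kappa(\lambda)\,D_\lambda\,q^{\langle\delta,\lambda\rangle+\eta(\lambda)}
\ \text{ at }q=0\,,\qquad
\kappa(-\lambda)^{-1}D'_\lambda\,q^{\langle\delta,\lambda\rangle-\eta(\lambda)}
\ \text{ at }q=\infty\,.
$$
In particular, $\langle\delta,\lambda\rangle+\eta(\lambda)\in\Z$.
\end{Lemma}

\begin{proof}
At $q=0$, the factor $(1-y^{-1})^{-1}$ has leading term $-y$ for
$y\in\cN^+_\lambda$ and $1$ for $y\in\cN^-_\lambda$. This gives the stated
coefficient. The exponent of $q$ is
$$
\frac12\sum_\Pi(n_\beta^2+n_\beta)
-\frac12\sum_{\cT_{<0}}(n_\beta^2-|n_\beta|)+\sum_{E_{<0}}|n_\beta|\,.
$$
The quadratic terms cancel by (A2) and \eqref{Pi}. What remains is
$$
\frac12\sum_\Pi n_\beta+\frac14\sum_\cT|n_\beta|
+\frac12\sum_E(|n_\beta|-n_\beta)
=\langle\delta,\lambda\rangle+\eta(\lambda)\,.
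$$
At $q=\infty$ the roles of $\cN^\pm_\lambda$ are exchanged. The exponent is
$\frac12\sum_\Pi(n_\beta^2+n_\beta)-\frac12\sum_{\cT_{>0}}(n_\beta^2+n_\beta)
-\sum_{E_{>0}}n_\beta$, which reduces in the same way to
$\langle\delta,\lambda\rangle-\eta(\lambda)$.
\end{proof}

\section{Windows in equivariant K-theory}\label{s_win}

\subsection{Windows and walls}

\subsubsection{}

For a slope $s\in\Char(G)\otimes\R$ put
$\phi_s(\lambda)=\langle s+\delta,\lambda\rangle+\eta(\lambda)$, and define the
\emph{window}
$$
\cW_s=\{f\in K_G(Z):\ \deg_\lambda f\le\phi_s(\lambda)
\text{ for all }\lambda\in\Lambda\}\,.
$$
The conditions for $\lambda$ and $-\lambda$ together say that the weights $k$ of
$\res_\lambda f$ satisfy
\begin{equation}\label{twosided}
|k-\langle s+\delta,\lambda\rangle|\le\eta(\lambda)\,.
\end{equation}
Clearly $\cL\,\cW_s=\cW_{s+\cL}$.

\subsubsection{}

The \emph{walls} are the hyperplanes $\{s:\langle s,\rho\rangle=n\}$, where
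$n\in\Z$ and $\rho$ is a ray of nonzero degree. They form a locally finite
periodic arrangement, and the components of its complement are the
\emph{alcoves}. By Lemmas \ref{rays} and \ref{asymp}, the window $\cW_s$
depends only on the integers $\lfloor\langle s,\rho\rangle\rfloor$. So it is
constant on each alcove, and $\cW_s\subset\cW_x$ for every $x$ in the closure
of the alcove of $s$.

We perturb $\theta$ so that it is transverse to all walls. Below, $\eps>0$ is
sufficiently small, and $\nabla$ is the alcove containing $-\eps\theta$.

\subsection{Extension of classes to the stack}

\subsubsection{}

\begin{Proposition}\label{surj}
For every $s$, the restriction $\cW_s\to K$ is surjective.
\end{Proposition}

We first prove a version for the torus $H$. Put
$\eta_H(\lambda)=\frac14\sum_{\beta\in Y+E}|n_\beta|$, which is positive for
$\lambda\neq0$.

\begin{Lemma}\label{abelian}
Let $c\in\Char(H)\otimes\R$. Every class in $K_H(Z)$ agrees on $Z^{ss}$ with a
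class $g$ such that
$\deg_\lambda g\le\langle c,\lambda\rangle+\eta_H(\lambda)$ for all $\lambda$.
\end{Lemma}

\begin{proof}
By Lemma \ref{rays}, only rays have to be considered. Degrees are integers, so
the claim for a point sufficiently close to $c$ implies the claim for $c$. We
may therefore assume that the sets
$(\Z-\langle c,\rho\rangle)/\eta_H(\rho)$ are disjoint for distinct rays
$\rho$. For $g\in K_H(Z)$ put
$$
r(g)=\max_\rho\frac{\deg_\rho g-\langle c,\rho\rangle}{\eta_H(\rho)}\,.
$$
Its finite values lie in a closed discrete subset of $\R$. So it suffices to
show that if $r=r(g)>1$, then $r(g-h)<r$ for some $h$ which vanishes on
$Z^{ss}$.

Let $\rho$ be the unique ray at which the maximum is attained, and let
$a\in K_H(Z^\rho)$ be the top component of $\res_\rho g$. Choose $\rho'=\pm\rho$
with $\langle\theta,\rho'\rangle\le0$. Set $U=Y_{<0}\oplus E_{>0}$, where the
signs refer to $\rho'$. Let $\Kos(U)$ be the Koszul complex on $Y$ of the
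section $y\mapsto(y_{<0},\mu(y)_{>0})$.

By (A2), the $H$-weights of $Y\oplus E^\vee$ not orthogonal to $\rho$ form
opposite pairs. Up to sign, $U$ has one weight from each pair. So there is a
signed character $u$ with
$$
u\,\eu(U)=\prod_j(1-\nu_j)\,,\qquad\langle\nu_j,\rho\rangle<0\,,
$$
where the $\nu_j$ represent these pairs. Let $p:Y\to Y^\rho$ be the projection
and set
$$
h=u\cdot p^*a\otimes\Kos(U)\,.
$$
This class is supported on $Z\cap Y_{\ge0}$, so it vanishes on $Z^{ss}$ by
\eqref{HM}. Also $\res_\rho h=a\prod_j(1-\nu_j)$, and hence
$\deg_\rho(g-h)<\deg_\rho g$.

Now let $\lambda\ne\rho$ be another ray and put
$m=\sum_j\max(\langle\nu_j,\lambda\rangle,0)$. For $N\gg0$,
$$
Y^{N\rho+\lambda}=Y^\rho\cap Y^\lambda\,,\qquad
\eta_H(N\rho+\lambda)=N\eta_H(\rho)+\eta_H(\lambda)-m\,.
$$
Apply Lemma \ref{rays} to $g$ and $\phi=c+r\eta_H$ at $N\rho+\lambda$. Since $a$
has $\rho$-weight exactly $\phi(\rho)$, the $\lambda$-weights of the restriction
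of $a$ to $Y^\rho\cap Y^\lambda$ are at most
$\langle c,\lambda\rangle+r(\eta_H(\lambda)-m)$. The terms of $u\Kos(U)$ are
products of distinct $\nu_j$, so their $\lambda$-weights are at most $m$. Thus
$$
\deg_\lambda h\le\langle c,\lambda\rangle+r\eta_H(\lambda)-(r-1)m
\le\phi(\lambda)\,.
$$
Therefore $\deg_\lambda(g-h)\le\phi(\lambda)$. The inequality is strict, because
$\phi(\lambda)\notin\Z$ by the choice of $c$. So $r(g-h)<r$.
\end{proof}

\subsubsection{}

\begin{proof}[Proof of Proposition \ref{surj}]
Let $B\supset H$ be a Borel subgroup and $\fn=\fg/\mathrm{Lie}\,B$. Let $\varpi$
be half the sum of the weights of $\fn$. Pushforward along $G/B$ gives a map
$$
\mathcal D_G:K_H(Z)=K_G(G/B\times Z)\to K_G(Z)\,.
$$
It commutes with restriction to $Z^{ss}$ and is a left inverse of the
forgetful map.

Extend a given $\gamma\in K$ to $Z$ in any way. Apply Lemma \ref{abelian} with
$c=s+\delta-\varpi$ to obtain $g$, and set $f=\mathcal D_G(g)$. Then
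$f|_X=\gamma$. We claim that $f\in\cW_s$.

Localization gives
$\eu(\fn)\cdot1=\sum_{w\in W}(-1)^we^{w\varpi-\varpi}[\cO_{wB}]$ in the
torsion-free module $K_H(G/B)$. Hence
$$
\eu(\fn)\,f=\sum_{w\in W}(-1)^w\,e^{w\varpi-\varpi}\,w(g)
\qquad\text{in }K_H(Z)\,.
$$
Since $\eta_H$ is $W$-invariant and $wc+w\varpi-\varpi=c$, we get
$\deg_\lambda(\eu(\fn)f)\le\langle c,\lambda\rangle+\eta_H(\lambda)$.

The top $\lambda$-component of $\eu(\fn)$ has weight
$\frac14\sum_{\beta\in\fg}|n_\beta|-\langle\varpi,\lambda\rangle$, and it is a unit
times $\eu(\fn^\lambda)$. Multiplication by $\eu(\fn^\lambda)$ is injective on
classes $a$ that come from $K_{G_\lambda}(Z^\lambda)$. Indeed,
$\mathcal D_{G_\lambda}(\eu(\fn^\lambda)a)=|W_\lambda|\,a$, where $W_\lambda$ is the
Weyl group of $G_\lambda$. So the degrees add, and
\[
\deg_\lambda f\le\langle c+\varpi,\lambda\rangle+\eta_H(\lambda)
-\tfrac14\sum_{\beta\in\fg}|n_\beta|=\phi_s(\lambda)\,.\qedhere
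\]
\end{proof}

\section{Wall operators}

\subsection{Vertices with a slope}

\subsubsection{}

For $m\in\R$, let $K^{[m]}\subset K_\loc$ consist of the elements whose
expansion at $q=0$ has only exponents $\ge m$ and whose expansion at
$q=\infty$ has only exponents $\le m$. Then
\begin{equation}\label{rigid}
K^{[m]}\cap K[q^{\pm1}]=
\begin{cases}q^mK\,,&m\in\Z\,,\\0\,,&m\notin\Z\,.\end{cases}
\end{equation}
Call a series $\sum a_dz^d$ \emph{$s$-balanced} if $a_d\in K^{[-(s,d)]}$ for all
$d$. Call an operator $s$-balanced if it takes $K$ to $s$-balanced series. The
$s$-balanced operators of the form $1+O(z)$ form a group.

\begin{Lemma}\label{balanced}
If $f\in\cW_s$, then $\bV(f)$ is $s$-balanced. If in addition $s$ lies in an
alcove and $f|_X=0$, then $\bV(f)=0$.
\end{Lemma}

\begin{proof}
The first claim follows term by term from \eqref{Vsum}, Lemma \ref{asymp} and
\eqref{twosided}. For the second, suppose that $a_dz^d$ is a nonzero term of
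$\bV(f)$ with $(\theta,d)$ minimal. Then $d\ne0$, and $a_d\in K[q^{\pm1}]$ by
\eqref{poly}. We can move $s$ within its alcove so that $(s,d)\notin\Z$. This
contradicts \eqref{rigid}.
\end{proof}

\subsubsection{}

Let $s$ lie in an alcove. By Proposition \ref{surj} and Lemma \ref{balanced},
the rule
$$
\bV_s(z)\,\big(f|_X\big)=\bV(f)\,,\qquad f\in\cW_s\,,
$$
defines an operator $\bV_s=1+O(z)$. It depends only on the alcove, and it is
$x$-balanced for all $x$ in the closure of the alcove. By \eqref{poly}, the
operator $\bJ\bV_s$ has coefficients that are Laurent polynomials in $q$.
Formula \eqref{Vsum} gives $\bV(\cL f)(z)=\cL\,\bV(f)(zq^{-\cL})$, and so
\begin{equation}\label{period}
\bV_{s}(zq^{\cL})\,\cL=\cL\,\bV_{s-\cL}(z)\,.
\end{equation}

\begin{Proposition}\label{capping}
We have $\bJ=\bV_\nabla^{-1}$, and therefore
$\bM_\cL=\cL\,\bV_{\nabla-\cL}^{-1}\bV_\nabla$.
\end{Proposition}

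\begin{proof}
By Proposition \ref{vertex}, the coefficients of $\bJ$ of nonzero degree map
$K$ to $K^{[m]}$ for every $m\in[0,1]$. Fix $d\neq0$, and take
$s=-\eps\theta\in\nabla$ with $\eps(\theta,d)<1$. Then $\bJ$ is $s$-balanced in
all degrees that contribute to the coefficient of $z^d$ in $\bJ\bV_\nabla$. So
this coefficient takes values in $K^{[\eps(\theta,d)]}\cap K[q^{\pm1}]=0$. The
second formula follows from \eqref{qde} and \eqref{period}.
\end{proof}

\subsection{Computation of $\bM_\cL(z)$}

\subsubsection{}

Let $x\in\Char(G)\otimes\R$ be any point. For $f\in\cW_x$ and a cone $\sigma$,
let $\tp_{x,\sigma}f$ be the component of $\res_\lambda f$ of weight
$\phi_x(\lambda)$, where $\lambda\in\sigma$. By Lemmas \ref{rays} and
\ref{asymp}, it does not depend on $\lambda$, and it vanishes unless $x$ is
integral on $\overline\sigma\cap\Lambda$.

Call a cone $\sigma$ \emph{effective} if it is dominant and
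$F_\sigma\neq\varnothing$. Passing from $\lambda\in\sigma$ to a point of
$\overline\sigma$ can only enlarge $Y_{\ge0}$. So by \eqref{HM}, $\theta$ is
positive on $\overline\sigma\setminus\{0\}$ for an effective cone. Hence
\begin{equation}\label{gsigma}
g_\sigma(z)=\sum_{\lambda\in\sigma\cap\Lambda}\kappa(\lambda)\,z^\lambda
\end{equation}
is a well-defined series. As the generating function of a rational cone, it
is a rational function with denominator $\prod_\rho(1-\kappa(\rho)z^\rho)$,
where $\rho$ runs over the rays in $\overline\sigma$.

\subsubsection{}

\begin{Theorem}\label{main}
Let $X$ satisfy \textup{(A1)} and \textup{(A2)}, and let $\Pi$ satisfy
\eqref{Pi}.

\textup{(1)} Let $x\in\Char(G)\otimes\R$. For $\gamma\in K$ choose
$f\in\cW_{x+\eps\theta}$ with $f|_X=\gamma$. Then
\begin{equation}\label{Bformula}
\boxed{\quad
\bB_x(z)\,\gamma=\sum_{\sigma\textup{ effective}}g_\sigma(zq^{-x})\;
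\ind_\sigma\big(D_\sigma\,\tp_{x,\sigma}f\big)\quad}
\end{equation}
does not depend on the choice of $f$, and
$\bB_x=\bV_{x-\eps\theta}^{-1}\bV_{x+\eps\theta}$.

\textup{(2)} Let a generic path from $\nabla$ to $\nabla-\cL$ cross the walls at
$x_1,\dots,x_m$, in this order. Put $e_k=1$ if it passes from the side of
$x_k+\eps\theta$ to the side of $x_k-\eps\theta$, and $e_k=-1$ otherwise. Then
\begin{equation}\label{Mformula}
\boxed{\quad
\bM_\cL(z)=\cL\;\bB_{x_m}(z)^{e_m}\cdots\bB_{x_1}(z)^{e_1}\quad}
\end{equation}
\end{Theorem}

\begin{proof}
Write $\bV_\pm=\bV_{x\pm\eps\theta}$ and consider
$$
B=\bV_-^{-1}\bV_+=(\bJ\bV_-)^{-1}(\bJ\bV_+)\,.
$$
The first expression shows that $B$ is $x$-balanced. The second shows that its
coefficients are Laurent polynomials in $q$. By \eqref{rigid}, the operator
$B(zq^x)$ does not depend on $q$.

We compute it from the identity $\bV_+(zq^x)=\bV_-(zq^x)\,B(zq^x)$, by taking
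the coefficient of $q^0$ in the expansion at $q=0$. The operator $\bV_-$ is
$(x-\eps\theta)$-balanced. So the coefficient of $z^d$ in $\bV_-(zq^x)$ has only
exponents $\ge\eps(\theta,d)$, and these are positive for $d\neq0$. Therefore
$$
B(zq^x)\,\gamma=\lim_{q\to0}\bV(f)(zq^x)\,.
$$
In \eqref{Vsum}, after the shift $z\mapsto zq^x$, the component of
$\res_\lambda f$ of weight $k$ contributes in orders $q^{\phi_x(\lambda)-k}$ and
higher, by Lemma \ref{asymp}. Since $f\in\cW_x$, only $k=\phi_x(\lambda)$
survives in the limit. The contribution of $\lambda\in\sigma$ is thus
$$
\kappa(\lambda)\,z^\lambda\,\ind_\sigma\big(D_\sigma\tp_{x,\sigma}f\big)\,.
$$
Summing over each cone gives the right side of \eqref{Bformula}. This proves
(1). By (1), the product of wall operators in \eqref{Mformula} telescopes to
$\bV_{\nabla-\cL}^{-1}\bV_\nabla$. So (2) follows from Proposition
\ref{capping}.
\end{proof}

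\subsubsection{}

\begin{Corollary}\label{cor}
The operators $\bB_x^{\pm1}$ and $\bM_\cL$ are rational in $z$. The poles of
$\bB_x^{\pm1}$ lie on the divisors
$$
\kappa(\pm\rho)^{\pm1}\,q^{-\langle x,\rho\rangle}\,z^\rho=1\,,
$$
where $\rho$ is an effective ray with $\langle x,\rho\rangle\in\Z$. The product
of wall operators along a path depends only on its endpoints, and
$\bB_{x+\cL}(z)=\cL\,\bB_x(zq^{-\cL})\,\cL^{-1}$.
\end{Corollary}

\begin{proof}
For $\bB_x$, the first two claims follow from \eqref{Bformula}. For the inverse,
expand $\bV_-(zq^x)=\bV_+(zq^x)\bB_x(zq^x)^{-1}$ at $q=\infty$. The argument
above gives \eqref{Bformula} for $\bB_x^{-1}$, with $f\in\cW_{x-\eps\theta}$ and
with $\kappa(\lambda)$, $D_\sigma$, $\tp_{x,\sigma}$ replaced by
$\kappa(-\lambda)^{-1}$, $D'_\sigma$, $\tp_{x,-\sigma}$. The last two claims
follow from Theorem \ref{main}(1) and \eqref{period}.
\end{proof}

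\begin{Remark}\label{r_crit}
The proof of Lemma \ref{balanced} applies in any quotient module of $K$ to
which $\bJ$ and the line bundles descend. Hence $\bV_s$, $\bB_x$ and Theorem
\ref{main} descend to it as well. The quotient of interest is the K-group of
matrix factorizations of an invariant function with zero locus $S$.
\end{Remark}

\section{Nakajima varieties}

\subsection{Wall operators for quivers}

\subsubsection{}\label{s_norm}

Let $X$ be a symplectic reduction and let $\Pi$ be a polarization, so that
$\cT=\Pi+\hbar^{-1}\Pi^\vee$. Serre duality gives
$$
\Big(\mathscr K_{\mathrm{vir}}\otimes
\frac{\det\underline\Pi|_{p_1}}{\det\underline\Pi|_{p_2}}\Big)^{1/2}
=\hbar^{(\operatorname{rk}\Pi-(\det\Pi,d))/2}\;\mathsf{t}\,.
$$
The left side is the twist in the symmetrized virtual structure sheaf of
\cite{O}. Exchanging $p_1$ and $p_2$ in it amounts to taking the opposite
polarization. So our $\bM_\cL$ becomes that of \cite{OS}, including its sign
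modification of $z$, after the substitution
$$
z^d\mapsto(-\hbar^{-1/2})^{(\det\Pi,d)}z^d\,.
$$
We make this substitution for symplectic reductions from now on. From the
definition,
$\kappa(\lambda)=\prod_{\beta\in\Pi}(-1)^{n_\beta}\hbar^{\max(n_\beta,0)}$. The
substitution turns this into $\hbar^{\Delta(\lambda)}$, and \eqref{gsigma} becomes
\eqref{monopole}.

\subsubsection{}

Now let $X=\cM(\bv,\bw)$ be a Nakajima variety with $G=\prod GL(V_i)$ and with
Cartan matrix $\mathsf C$. We take the standard stability condition
$\theta=\prod\det V_i$ and impose no support condition. We enlarge the
arrangement in $\Lambda\otimes\R$ to all hyperplanes $\lambda_{i,a}=0$ and
$\lambda_{i,a}=\lambda_{j,b}$.

Up to sign, the rays are then the vectors with entries $0$ and $1$, and the
walls are $(s,\alpha)\in\Z$ for $0<\alpha\le\bv$. By \eqref{HM}, an effective cone
has only nonnegative rays. It is determined by their degrees, which form a
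chain $\alpha_1<\dots<\alpha_k$, and the rays are a basis of the lattice in its
span. So \eqref{Bformula} reads
\begin{equation}\label{quiverB}
\bB_x(z)\,\gamma=\sum_{k\ge0}\ \sum_{0<\alpha_1<\dots<\alpha_k\le\bv}\
\prod_{j=1}^k\frac{y_{\alpha_j}}{1-y_{\alpha_j}}\;
\ind_\sigma\big(D_\sigma\tp_{x,\sigma}f\big)\,,
\end{equation}
where $\sigma$ is the cone of the chain, all $(x,\alpha_j)$ are integers, and
$$
y_\alpha=z^\alpha\,q^{-(x,\alpha)}\,
\hbar^{(\alpha,\,\bw-\mathsf C(\bv-\alpha))/2}\,.
$$

\subsection{Identification of $\bB_x$ and $\BOS_x$}

\subsubsection{}\label{s_facts}

We recall what we need from \cite{OS}. Scalars are now extended to a field
containing the equivariant parameters, $q$, and the series in $z$.

For a generic point $x$ of a wall, the wall $R$-matrix has the form
$R^-=1+\sum_{\alpha>0}R_\alpha$. The term $R_\alpha$ adds $\alpha$ to the dimension
vector in the first tensor factor and subtracts it in the second. It is a
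monomial in the spectral parameter, of degree determined by $(x,\alpha)$, and
it vanishes unless $(x,\alpha)\in\Z$. On a tensor product of modules,
$\hbar^\Omega R^-$ is the ordered product of the operators $\hbar^\Omega R^-$ for
the factors. Here $\Omega$ is bilinear in the pairs $(\bv,\bw)$ of the two
modules. See \cite[Sections 2 and 3]{OS}.

Let $J^-=1+\sum_{\alpha>0}J_\alpha$ solve the ABRR equation
\begin{equation}\label{abrr}
R^-\;z^{-\bv}_{(1)}\,J^-z^{\bv}_{(1)}=\hbar^{-\Omega}J^-\hbar^{\Omega}\,.
\end{equation}
Then $\BOS_x$ is obtained from $(J^-)^{-1}$ by applying the antipode to the
second factor, multiplying the two factors, and shifting $z$ by $q^{-x}$ and
by a power of $\hbar$ that depends on $(\bv,\bw)$ \cite[Section 5.2]{OS}. It is
normally ordered: the raising operators stand on the left. It has the
periodicity stated in Corollary \ref{cor} \cite[Proposition 12]{OS}.

For $\cL=\prod(\det V_i)^{m_i}$ with all $m_i>0$, put
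$\BOS_\cL=\cL\,\BOS_{x_m}\cdots\BOS_{x_1}$, along a generic segment from
$s\in\nabla$ to $s-\cL$. We use two results of \cite[Section 5.4]{OS}.
\begin{itemize}
\item[(a)] $\bM_\cL$ is a scalar multiple of $\BOS_\cL$ (Theorem 9).
\item[(b)] Let $u\in\C^\times$ scale the summand $\bw'$ of a framing $\bw'+\bw$.
Consider the diagonal blocks of $\bM_\cL$ and $\BOS_\cL$, in the stable basis,
at the fixed component $\cM(0,\bw')\times\cM(\bv,\bw)$. As $u\to0$, they tend
to the operators $\bM_\cL$ and $\BOS_\cL$ of $\cM(\bv,\bw)$, with the same shift
of $z$ by a power of $\hbar$ (Propositions 14 and 15).
\end{itemize}

\subsubsection{}

\begin{Theorem}\label{const}
For every Nakajima variety with the standard stability condition, we have
$\bM_\cL=\BOS_\cL$. That is, $\Const=1$ in \eqref{OSformula}. Moreover,
$\BOS_x$ is given by \eqref{quiverB} for every generic point $x$ of every wall.
\end{Theorem}

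The proof compares two dimensions for large framing. Fix $\bv\ne0$, $\bw$ and
$\cL$. Put $X_N=\cM(\bv,\bw+(N,\dots,N))$ and $|\bv|=\sum\bv_i$.

\begin{Lemma}\label{large}
There is $c>0$ such that, for $N\gg0$, the operator $\cL^{-1}\bM_\cL$ is the
identity on a subspace of $K(X_N)$ of dimension at least $cN^{|\bv|}$.
\end{Lemma}

\begin{proof}
This is a form of the large framing vanishing of \cite{O}. Write
$\delta=\sum\delta_i\det V_i$ and $|\lambda|=\sum|\lambda_{i,a}|$. Consider the
symmetric Laurent polynomials $\tau$ in the Chern roots $\xi_{i,a}$ of the $V_i$
in which every exponent of $\xi_{i,a}$ is within $N/4$ of $\delta_i$. They form a
space of dimension at least $cN^{|\bv|}$.

This space injects into $K(X_N)$. Indeed, $X_N$ contains the product of the
Grassmannians of quotients $\C^{\bw_i+N}\to V_i$. Schur polynomials with at most
$N/2\le\bw_i+N-\bv_i$ columns are linearly independent in its K-theory.

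Let $f$ be $\tau$ times the Koszul complex of $\mu$. Then $f$ restricts to
$\tau$, and
$$
\deg_\lambda f\le\langle\delta,\lambda\rangle+(N/4+c')\,|\lambda|
$$
with $c'$ independent of $N$. The framing alone gives
$\eta(\lambda)\ge N|\lambda|/2$. So $f\in\cW_\nabla\cap\cW_{\nabla-\cL}$ for
$N\gg0$. Then $\bV_\nabla\tau=\bV(f)=\bV_{\nabla-\cL}\tau$, and Proposition
\ref{capping} applies.
\end{proof}

\begin{Lemma}\label{rank}
On $K(X_N)$, the operator $\BOS_x-1$ has rank $O(N^{|\bv|-1})$.
\end{Lemma}

\begin{proof}
Let $\mathsf F=\bigoplus_{\bv'}\mathsf F_{\bv'}$ be the K-theory of all quiver
varieties with the framing of $X_N$. It is a tensor product of $O(N)$
fundamental modules $\mathsf F^{i}(a_k)$, where $i$ is a vertex and $a_k$ is a
framing weight. A fundamental module has finite-dimensional weight spaces and
a one-dimensional vacuum. Hence $\dim\mathsf F_{\bv'}=O(N^{|\bv'|})$.

Let $\mathscr R_\alpha\subset\Hom(\mathsf F_{\bv-\alpha},\mathsf F_\bv)$ be spanned
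by the matrix elements of $R_\alpha$ in the second factor, taken in all
auxiliary modules $\mathsf U$. Solving \eqref{abrr} recursively expresses
$J_\alpha$ through products $R_{\alpha_1}\cdots R_{\alpha_r}$, with coefficients that
are scalars on each weight space. The same then holds for $(J^-)^{-1}$. So the
image of $\BOS_x-1$ lies in
$\sum_{0<\alpha\le\bv}\mathscr R_\alpha\mathsf F_{\bv-\alpha}$. It remains to bound
$\dim\mathscr R_\alpha$ independently of $N$.

Write $\hbar^\Omega R^-$ on $\mathsf F\otimes\mathsf U$ as a product over the
fundamental factors of $\mathsf F$, expand it, and move all the operators
$\hbar^\Omega$ to the left. Since $\Omega$ is bilinear, the commutations produce
diagonal operators on $\mathsf F$ that do not depend on $\mathsf U$. The terms of
$R_\alpha$ are then indexed by a word $(i_1,\alpha_1),\dots,(i_r,\alpha_r)$ with
$\alpha_j>0$ and $\sum\alpha_j=\alpha$, together with positions $k_1<\dots<k_r$ of
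factors of types $i_1,\dots,i_r$.

Take a matrix element in $\mathsf U$. Each term becomes the product of the
diagonal operator above, a monomial in $a_{k_1},\dots,a_{k_r}$ independent of
$\mathsf U$, and an operator $t$ on
$\mathsf F^{i_1}\otimes\dots\otimes\mathsf F^{i_r}$. The operator $t$ depends on the
word and on the matrix element, but not on the positions. So $\mathscr R_\alpha$
lies in the image of one linear map, defined on the collections $(t)$ indexed
by words. The set of words is finite and independent of $N$, and only weight
spaces of weight at most $\bv$ are involved. This gives the bound.
\end{proof}

\subsubsection{}

\begin{proof}[Proof of Theorem \ref{const}]
The case $\bv=0$ is trivial. The number of walls between $\nabla$ and
$\nabla-\cL$ does not depend on $N$. So by Lemma \ref{rank}, the operator
$\cL^{-1}\BOS_\cL$ is the identity on a subspace of $K(X_N)$ of codimension
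$O(N^{|\bv|-1})$. For $N\gg0$, this subspace has nonzero intersection with the
subspace of Lemma \ref{large}. Hence the scalar in (a) equals $1$ for $X_N$.
Applying (b) with $\bw'=(N,\dots,N)$, we get $\bM_\cL=\BOS_\cL$ for
$\cM(\bv,\bw)$.

Together with Theorem \ref{main}, this gives
$$
\bB_{x_m}\cdots\bB_{x_1}=\BOS_{x_m}\cdots\BOS_{x_1}\,,\qquad x_k=s-t_k\cL\,,
$$
with distinct $t_k$. Equation \eqref{abrr} shows by induction that
$J_\alpha=O(z^\alpha)$. So on both sides the $k$th factor has the form
$1+\sum_{d>0}b_{k,d}\,z^dq^{-(x_k,d)}$, with $b_{k,d}$ independent of $q$.

Suppose that the two sets of coefficients $b_{k,d}$ and $b'_{k,d}$ differ, and
take such a $d$ with $(\cL,d)$ minimal. Comparing the coefficients of $z^d$
gives $\sum_k(b_{k,d}-b'_{k,d})\,q^{-(x_k,d)}=0$. The exponents are distinct,
which is a contradiction. Thus $\bB_{x_k}=\BOS_{x_k}$ for all $k$.

Finally, every facet of the arrangement has a lattice translate that is
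crossed by such a segment, for a suitable $\cL$. Both families of operators
have the same periodicity, so they agree on every facet.
\end{proof}

\section{Examples}

\subsection{Linear quotients}

\subsubsection{}

Let $E=0$, with no support condition. Then $K_G(Y)$ is the ring of
$W$-invariant Laurent polynomials on $H\times T$. The window $\cW_x$ consists of
those whose Newton polytope lies in
$\{\chi:\langle\chi,\lambda\rangle\le\phi_x(\lambda)\text{ for all }\lambda\}$, and
$\tp_{x,\sigma}$ keeps the monomials on a face of this polytope. Localization on
$G/P_\sigma$ turns \eqref{Bformula} into
$$
\bB_x(z)\,f|_X=\sum_{\sigma\text{ effective}}g_\sigma(zq^{-x})
\sum_{w\in W/W_\sigma}w\Big(\tp_{x,\sigma}f
\prod_{\beta\in(Y-\fg)_{<0}}(1-\beta)\Big)\Big|_X\,.
$$
This computes the quantum difference equation of every symmetric quiver
variety.

\subsubsection{}

For example, take $G=\C^\times$ with coordinate $\xi$, and
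$$
Y=\sum_{i=1}^n(\xi/a_i+b_i/\xi)\,,\qquad\Pi=\sum_{i=1}^n\xi/a_i\,.
$$
Then $X$ is the total space of $\cO(-1)^{\oplus n}$ over $\mathbb{P}^{n-1}$. The
walls are the integers, and $\cW_\eps$ is spanned by $\xi,\dots,\xi^n$. With
$\kappa=(-1)^n\prod a_i/b_i$, we find
$$
\bB_0\,\xi^k=\xi^k\quad(0<k<n)\,,\qquad
\bB_0\,\xi^n=\xi^n+\frac{\kappa z}{1-\kappa z}\prod_{i=1}^n(\xi-b_i)\,,
$$
and $\bM_{\cO(1)}(z)=\bB_0(zq)\,\cO(1)$.

\subsection{Cotangent bundles of Grassmannians}

By Theorem \ref{const}, the formula for $\bM_{\cO(1)}$ in
\cite[Section 6.3.6]{OS} holds with $\Const=1$ for all $T^*\Gr(k,n)$. We check
directly the smallest case with $k>n/2$, namely $k=n=1$.

Here $X$ is a point, $Y=\xi+\hbar^{-1}\xi^{-1}$, $E=\hbar^{-1}$ and $\Pi=\xi-1$.
The class $f=\xi\,\cO_Z$ lies in $\cW_\eps$ and restricts to $1$. For the
positive ray $\sigma$ we have $\tp_{0,\sigma}f=\xi(1-\hbar)$ and
$D_\sigma=-\hbar^{-1}\xi^{-1}$. So \eqref{quiverB} gives
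$$
\bB_0(z)=1+\frac{\hbar^{1/2}z}{1-\hbar^{1/2}z}\,(1-\hbar^{-1})
=\frac{1-\hbar^{-1/2}z}{1-\hbar^{1/2}z}\,.
$$
On the other hand, evaluate the series of \cite[Section 6.3.5]{OS} on the
highest vector of $\C^2$. The parameter called $\hbar$ there is our
$\hbar^{1/2}$, and the result is
$$
\BOS_0(z)=1-\frac{1-\hbar^{-1}}{1-z^{-1}\hbar^{-1/2}}
=\frac{1-\hbar^{-1/2}z}{1-\hbar^{1/2}z}\,.
$$

\end{document}
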